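\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{letthm}{Theorem}
\renewcommand{\theletthm}{\Alph{letthm}}
\newtheorem{letcor}[letthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Hom}{Hom}

\title[Zariski's method in higher dimension]{Self-reproducing singularities and the failure of Zariski's method in higher dimension}
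\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Zariski, a normal surface is desingularized by repeatedly blowing up its singular points and normalizing. We prove that in dimension at least three, and in every characteristic including zero, there are normal varieties that no sequence of normalized blowups along equimultiple centers can desingularize. They exist in every birational class, and come from a threefold whose only point of maximal multiplicity reappears in its normalized blowup. We then give examples among isolated complete intersection singularities and among toric fourfolds.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a normal algebraic variety over an algebraically closed field $k$. When $X$ is a surface its singular points are finite in number, and the simplest way to improve them is to blow them up. The resulting surface need not be normal, so one normalizes it and starts again. Zariski \cite{Zar39} proved that in characteristic zero this process reaches a smooth surface after finitely many steps. The same holds in positive characteristic, and in fact for all excellent surfaces, by work of Abhyankar \cite{Abh56a} and Lipman \cite{Lip78}.

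In higher dimension one has to blow up subvarieties of positive dimension, and one asks that the multiplicity of $X$ be constant along them. Hironaka \cite{Hir64} desingularized all varieties of characteristic zero by blowing up \emph{permissible} centers, that is smooth centers along which the variety is normally flat. These centers have constant multiplicity, see \cite{Ben70}. Answering a question of Hironaka, Villamayor \cite{Vil14} later gave an algorithm governed by the multiplicity itself, in place of the Hilbert--Samuel function. Neither procedure normalizes.

On the other hand, the multiplicity increases neither under the blowup of a smooth center of constant multiplicity, by a theorem of Dade \cite{Dad60}, nor under normalization; the interplay of these two operations is discussed in \cite[\S4]{ABV20}. One is therefore led to ask whether Zariski's method extends to every dimension, once the centers are suitably chosen. To make the question precise, call \emph{equimultiple center} of $X$ any reduced closed subscheme $C\subsetneq X$ such that the multiplicity of $X$ is constant on each irreducible component of $C$. We do not require $C$ to be smooth. A \emph{Zariski sequence} is a finite sequence
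\[
X=X_0\longleftarrow X_1\longleftarrow\cdots\longleftarrow X_N
\]
in which each $X_{j+1}$ is the \emph{normalized blowup} of $X_j$ along an equimultiple center, that is the normalization of the blowup. It \emph{desingularizes} $X$ if $X_N$ is smooth. Is every normal variety desingularized by some Zariski sequence? As far as we know, this had not been decided in characteristic zero in any dimension greater than two.

Several other procedures are known to fail in higher dimension. Spivakovsky \cite{Spi89} showed that the theorem of Beppo Levi, which concerns ordinary blowups along centers of maximal dimension, does not extend to threefolds. Hauser and Perlega \cite{HP19} found cycles of point blowups in positive characteristic. In both cases other centers are available, and Hauser and Perlega stress that they have no cycle in which the choice of the center is forced. The normalized Nash blowup desingularizes complex surfaces \cite{Spi90}, but Castillo, Duarte, Leyton-\'Alvarez and Liendo \cite{CDLL26} found toric fourfolds that reappear in their own normalized Nash blowup.

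In this paper we answer the question in the negative, by means of a singularity that reproduces itself and leaves no choice of center. Fix a quadruple $c=(c_1,c_2,c_3,c_4)$ of distinct elements of $k$. Let $L_c$ be the field obtained from $k(x,y,t)$ by adjoining elements $s$ and $z$ such that
\begin{equation}\label{eq:main}
s^3=\frac{t}{xy},\qquad z^5=xy^3(s-c_1)(s-c_2)^2(s-c_3)^3(s-c_4)^4,
\end{equation}
and let $X_c$ be the normalization of $\A^3=\Spec k[x,y,t]$ in $L_c$.

\begin{letthm}\label{thmA}
In every characteristic, the normal affine threefold $X_c$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item\label{A:mult} It has a single point $p_c$ above the origin. This point has multiplicity $15$, and every other point has smaller multiplicity.
\item\label{A:blow} Its normalized blowup at $p_c$ contains an open subset isomorphic to $X_{c'}$, where $c'=(c_3,c_1,c_4,c_2)$, and $p_{c'}$ lies above $p_c$.
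\item\label{A:self} If $k$ has characteristic different from $2$ and $c=(1,\sqrt{-1},-\sqrt{-1},-1)$, then $X_{c'}$ is isomorphic to $X_c$.
\item\label{A:sand} There is a birational morphism $X_c\to\A^3$ sending $p_c$ to the origin.
\end{enumerate}
\end{letthm}

By \ref{A:mult}, an equimultiple center that contains $p_c$ coincides with this point in a neighborhood of it. By \ref{A:blow}, blowing it up brings us back to the same situation. Property \ref{A:sand} says that the singularity dominates a smooth point, like the sandwiched surface singularities of \cite{Spi90}, and this allows us to place it in any birational class.

\begin{letcor}\label{corB}
For an algebraic variety $V$ over $k$ the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item\label{B:dim} $V$ has dimension at most two;
\item\label{B:all} every normal variety birational to $V$ is desingularized by some Zariski sequence;
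\item\label{B:blow} the normalized blowup of $V$ along any nonzero coherent ideal sheaf is desingularized by some Zariski sequence.
\end{enumerate}
\end{letcor}

The implication \ref{B:dim} $\implies$ \ref{B:all} is the theorem of Zariski, Abhyankar and Lipman, and \ref{B:all} $\implies$ \ref{B:blow} is trivial. Note that our results concern equimultiple centers only. We make no claim about other centers, such as the whole singular locus of a threefold.

Let us describe the mechanism behind Theorem~\ref{thmA}. In Section~\ref{sec:prelim} we recall that a point of a normal cover of degree $e$ of affine space has multiplicity $e$ exactly when every function vanishing there has order at least one, the order being measured on the base. The ring of $X_c$ is graded by pairs of rational exponents of $x$ and $y$. Modulo the integers, the nonzero pairs are formed by two consecutive terms of the periodic Fibonacci sequence
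\[
\tfrac15,\ \tfrac35,\ \tfrac45,\ \tfrac25,\ \tfrac15,\ \tfrac35,\ \dots
\]
The polynomial in \eqref{eq:main} is chosen so that $4/5$ is the only exponent strictly between $0$ and $1$ that a regular function can have. One of the four classes then lowers the multiplicity along the $x$-axis, another one lowers it along the $y$-axis, and none lowers it at the origin. A normalized blowup shifts the sequence and so only permutes the four classes. The details are in Section~\ref{sec:threefold}. The idea of following exponents modulo the degree of a cyclic cover along a sequence of point blowups goes back to Abhyankar's counterexample to simultaneous resolution for surfaces \cite{Abh56b}.

\medskip
\begin{center}
$\diamond$
\end{center}
\medskip

Normal surface singularities are isolated, and Lipman's proof proceeds by reducing them to rational ones. One might hope that Zariski's method survives for one of these two classes of singularities. Our next results show that it does not.

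\begin{letthm}\label{thmC}
For every $n\geq3$, and in every characteristic, there is an $n$-dimensional affine complete intersection $X$ with exactly one singular point $p$ such that every variety in every Zariski sequence of $X$ has a point of multiplicity $\mult_pX$.
\end{letthm}

When $n=3$ and the characteristic is not $5$, one can take for $X$ the subvariety of $\A^7$ defined by
\begin{equation}\label{eq:ci}
\begin{aligned}
z_0^5&=y^3t^4+h_0, &\qquad z_1^5&=x^3y^2t^4+h_1,\\
z_2^5&=x^2y^4t^4+h_2, &\qquad z_3^5&=x^4t^4+h_3,
\end{aligned}
\end{equation}
where the $h_i\in k[x,y,t]$ are general polynomials with terms of degrees $30$ and $31$. The obstruction is stable under perturbation: it is present for all $h_i$ of order at least $30$, as long as the product of the four right-hand sides is squarefree.

\begin{letthm}\label{thmD}
Let $X$ be the toric fourfold obtained by normalizing the hypersurface
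\[
z^{27}=x_1\,x_2^{22}\,x_3^{25}\,x_4^{10}.
\]
Its torus-fixed point $p$ has multiplicity $27$, every other point has smaller multiplicity, and the normalized blowup of $X$ at $p$ contains an open subset isomorphic to $X$. No Zariski sequence desingularizes $X$.
\end{letthm}

In characteristic zero this fourfold is a quotient of $\A^4$ by a finite abelian group, so its singularities are log terminal and rational. Theorems~\ref{thmC} and~\ref{thmD} are proved in Sections~\ref{sec:ci} and~\ref{sec:toric}.

\section{Preliminaries on multiplicities and normalized blowups}\label{sec:prelim}

In this section we recall how to detect the points of largest multiplicity in a cover of affine space, and we formulate the obstruction that is common to all our examples.

Varieties are integral, separated and of finite type over $k$, and points are closed points. We denote by $\mult_pX$ the Hilbert--Samuel multiplicity of $\cO_{X,p}$. It is upper semicontinuous in $p$ (see for instance \cite{Vil14}), and it is preserved by smooth morphisms.

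\subsection{Finite covers of affine space}\label{ssec:covers}

Let $A$ be a polynomial ring in $n$ variables over $k$, let $K$ be its fraction field, and let $L$ be an extension of $K$ of finite degree $e$, not necessarily separable. The integral closure $R$ of $A$ in $L$ is a finite $A$-module. Set $X=\Spec R$.

For a point $q$ of $\A^n=\Spec A$, we denote by $\m_q$ its maximal ideal and by $\ord_q$ the $\m_q$-adic valuation of $K$. By a \emph{$q$-valuation} we mean a valuation $w\colon L^\times\to\Q$ whose restriction to $K^\times$ is $\ord_q$. It is nonnegative on $R$, and its center on $X$ is a point above $q$.

We use two classical facts about the multiplicity $e(I)$ of an ideal $I$ primary to the maximal ideal of a local ring. The first is Zariski's formula \cite[Ch.~VIII, \S10, Theorem~24 and Corollary~1]{ZS60}, which in our setting reads
\begin{equation}\label{eq:zariski}
\sum_{p\text{ above }q}e(\m_q\cO_{X,p})=e.
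\end{equation}
The second is Rees's theorem \cite[Proposition~11.2.1 and Theorem~11.3.1]{HS06}: two such ideals $I\subset J$ in the local ring of a variety have the same multiplicity if and only if $J$ is integral over $I$. The next statement is a well-known consequence of these facts; compare \cite{Vil14}.

\begin{prop}\label{prop:mult}
Let $p$ be a point of $X$ above $q$, with maximal ideal $\m_p\subset R$. Then $\mult_pX\leq e$, and the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item\label{m:1} $\mult_pX=e$;
\item\label{m:2} $\m_p$ is integral over $\m_qR$;
\item\label{m:3} $w(f)\geq1$ for every $f\in\m_p$ and every $q$-valuation $w$.
\end{enumerate}
When these conditions hold, $p$ is the only point above $q$, and the normalized blowup of $X$ at $p$ is the normalization of $\Bl_q\A^n$ in $L$.
\end{prop}

\begin{proof}
By \eqref{eq:zariski} we have $\mult_pX\leq e(\m_q\cO_{X,p})\leq e$. The second inequality is an equality if and only if $p$ is the only point above $q$, that is if and only if $\m_qR$ is $\m_p$-primary. By Rees's theorem, the first one is an equality if and only if $\m_p\cO_{X,p}$ is integral over $\m_q\cO_{X,p}$. Together these two conditions are equivalent to \ref{m:2}, so \ref{m:1} and \ref{m:2} are equivalent.

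A $q$-valuation is at least $1$ on $\m_qR$, hence on its integral closure, so \ref{m:2} implies \ref{m:3}. Conversely, assume \ref{m:3}. Let $T^d+a_1T^{d-1}+\dots+a_d$ be the minimal polynomial over $K$ of an element $f$ of $\m_p$; its coefficients lie in $A$. Extend $\ord_q$ to a valuation $\overline w$ of an algebraic closure $\overline K$. Each root has the form $\sigma(f)$ for a $K$-embedding $\sigma\colon L\to\overline K$, and $\overline w\circ\sigma$ is a $q$-valuation, so every root has value at least $1$. Therefore $a_j\in\m_q^j$ for all $j$, and $f$ is integral over $\m_qR$.

Finally, under \ref{m:2} the Rees algebra $\bigoplus_j\m_p^j$ is finite over $\bigoplus_j\m_q^jR$, which is finite over $\bigoplus_j\m_q^j$. We get a finite morphism $\Bl_pX\to\Bl_q\A^n$, and the last assertion follows.
\end{proof}

\begin{cor}\label{cor:drop}
Suppose that $0<w(f)<1$ for some $f\in R$ and some $q$-valuation $w$. Then every point of $X$ above $q$ has multiplicity smaller than $e$.
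\end{cor}

\begin{proof}
A point $p$ of multiplicity $e$ above $q$ would be the only point above $q$, hence the center of $w$. Then $f$ would belong to $\m_p$, contradicting condition \ref{m:3}.
\end{proof}

\subsection{Traps}

\begin{defi}\label{def:trap}
Let $e\geq2$ be an integer. A \emph{trap of multiplicity $e$} is a collection $\cT$ of pairs $(X,p)$, where $X$ is a normal variety and $p$ is a point of multiplicity $e$, such that for every $(X,p)$ in $\cT$:
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} $p$ is isolated in the set of points of $X$ of multiplicity $e$;
\item\label{T2} there are a pair $(X',p')$ in $\cT$ and an open immersion of $X'$ into the normalized blowup of $X$ at $p$ that sends $p'$ to a point above $p$.
\end{enumerate}
A normal variety $Y$ \emph{meets} $\cT$ if, for some $(X,p)$ in $\cT$, there are an open subset $U$ of $Y$ and a smooth morphism $U\to X$ whose image contains $p$.
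\end{defi}

\begin{prop}\label{prop:trap}
Let $Y$ be a normal variety that meets a trap $\cT$ of multiplicity $e$. Then every variety in every Zariski sequence of $Y$ meets $\cT$, and in particular has a point of multiplicity $e$.
\end{prop}

\begin{proof}
It is enough to show that the normalized blowup $Y'$ of $Y$ along an equimultiple center $C$ meets $\cT$. Let $\rho\colon U\to X$ and $p$ be as in the definition. The fiber $Z=\rho^{-1}(p)$ is nonempty and smooth. By \ref{T1}, after shrinking $U$ around $Z$ we may assume that $Z$ is exactly the set of points of $U$ of multiplicity $e$.

If $Z$ is not contained in $C$, then $U\setminus C$ is an open subset of $Y'$ whose image under $\rho$ contains $p$, and we are done.

Suppose that $Z\subset C$. The multiplicity is equal to $e$ along each irreducible component of $C$ that intersects $Z$, so the trace on $U$ of such a component is contained in $Z$. After removing the other components from $U$ we have $C\cap U=Z$. This is an equality of schemes, since both sides are reduced. Blowups and normalizations commute with smooth base change, so the preimage of $U$ in $Y'$ is $U\times_X\widetilde X$, where $\widetilde X$ is the normalized blowup of $X$ at $p$. Take $(X',p')$ as in \ref{T2}. Then $U\times_XX'$ is open in $Y'$ and smooth over $X'$, and its fiber over $p'$ is $Z$, which is nonempty.
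\end{proof}

\section{A self-reproducing threefold}\label{sec:threefold}

In this section we prove Theorem~\ref{thmA} and Corollary~\ref{corB}. We use the notation of \S\ref{ssec:covers} with $A=k[x,y,t]$ and $L=L_c$. The field $K(s)=k(x,y,s)$ has degree $3$ over $K=k(x,y,s^3)$, and the equation for $z$ in \eqref{eq:main} is Eisenstein at the prime $x$ of $k[x,y,s]$. Hence $e=15$.

\subsection{The coordinate ring}

The second equation in \eqref{eq:main} expresses $x$ in terms of $s$, $y$ and $z$. Thus $L=k(s,y,z)$, and $A$ is contained in the Laurent polynomial ring $B=k(s)[y^{\pm1},z^{\pm1}]$. We grade $B$ by the lattice
\[
M=\big\{(u,v)\in\Q^2 \,\big|\, 5u\in\Z,\ v-3u\in\Z\big\},
\]
giving $k(s)$, $y$ and $z$ the degrees $(0,0)$, $(0,1)$ and $(1/5,3/5)$. Then $x$ and $t$ are homogeneous of degrees $(1,0)$ and $(1,1)$. The piece of $B$ of degree $(u,v)$ is generated over $k(s)$ by
\[
\chi_{u,v}=z^{5u}\,y^{v-3u}\prod_{i=1}^4(s-c_i)^{-\lfloor iu\rfloor}.
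\]
Writing $\langle\cdot\rangle$ for the fractional part, we have
\begin{equation}\label{eq:fifth}
\chi_{u,v}^5=x^{5u}y^{5v}\prod_{i=1}^4(s-c_i)^{5\langle iu\rangle}.
\end{equation}
Set $\delta(u)=\sum_{i=1}^4\langle iu\rangle$. This number is $0$ if $u$ is an integer, and it is $(1+2+3+4)/5=2$ otherwise.

\begin{lem}\label{lem:ring}
The ring $R$ is a graded subring of $B$. Its nonzero elements of degree $(u,v)$ are the products $P(s)\chi_{u,v}$, where $P$ is a nonzero polynomial such that
\begin{equation}\label{eq:bound}
\deg P+\delta(u)\leq3\min(u,v).
\end{equation}
\end{lem}

\begin{proof}
The ring $B$ is normal with fraction field $L$, so $R$ is the integral closure in $B$ of the graded subring $A$. It is therefore graded, see \cite[Theorem~2.3.2]{HS06}.

Let $a$ and $b$ be integers and let $Q\in k(s)^\times$. We claim that $x^ay^bQ(s)$ is integral over $A$ if and only if $Q$ is a polynomial of degree at most $3\min(a,b)$. The condition is sufficient because $(x^ay^bs^l)^3=x^{3a-l}y^{3b-l}t^l$. Conversely, suppose that $x^ay^bQ(s)$ is integral over $A$. It then belongs to the normal ring $k[x^{\pm1},y^{\pm1},s]$, so $Q$ is a polynomial. Consider the two monomial valuations in the variables $(x,y,s^{-1})$ with weights $(3,0,1)$ and $(0,3,1)$. They are nonnegative on $A$, and on our element they take the values $3a-\deg Q$ and $3b-\deg Q$. This proves the claim.

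For $P\in k(s)^\times$, the element $P\chi_{u,v}$ is integral over $A$ if and only if its fifth power is. By \eqref{eq:fifth} this power is $x^{5u}y^{5v}Q$, where $Q=P^5\prod_i(s-c_i)^{5\langle iu\rangle}$. Since $0\leq5\langle iu\rangle<5$, the function $Q$ is a polynomial if and only if $P$ is, and then $\deg Q=5(\deg P+\delta(u))$. The lemma now follows from the claim.
\end{proof}

\subsection{The point of maximal multiplicity}

We now prove part \ref{A:mult} of Theorem~\ref{thmA}. By Lemma~\ref{lem:ring} the degrees of $R$ lie in the quadrant $u,v\geq0$, and the piece of degree $(0,0)$ is $k$. The other pieces therefore span a maximal ideal, which defines a point $p_c$ above the origin.

\begin{lem}\label{lem:origin}
The point $p_c$ has multiplicity $15$, and it is the only point above the origin.
\end{lem}

\begin{proof}
Let $w$ be a $0$-valuation. We have $w(x)=w(y)=w(t)=1$, hence $w(s)=-1/3$, and a polynomial of degree $d$ in $s$ has value $-d/3$. Let $f=P\chi_{u,v}$ be a nonzero homogeneous element of $R$ with $(u,v)\neq(0,0)$. By \eqref{eq:fifth} and \eqref{eq:bound},
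\[
w(f)=u+v-\frac{\deg P+\delta(u)}3\geq\max(u,v).
\]
If $u$ is an integer then so is $v$, and $\max(u,v)\geq1$. If not, then $\delta(u)=2$, and \eqref{eq:bound} gives $u,v\geq2/3$. The only multiple of $1/5$ in the interval $[2/3,1)$ is $4/5$, and $(4/5,4/5)$ does not belong to $M$. So $\max(u,v)\geq1$ in this case too. Hence $w\geq1$ on the maximal ideal of $p_c$, and Proposition~\ref{prop:mult} applies.
\end{proof}

\begin{lem}\label{lem:elsewhere}
Every point of $X_c$ other than $p_c$ has multiplicity smaller than $15$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:mult} no multiplicity exceeds $15$. The points of multiplicity $15$ thus form a closed set, whose image $Z$ in $\A^3$ is closed. We have to show that $Z=\{0\}$.

The grading defines an action of $\Hom(M,k^\times)$ on $X_c$, and this group surjects onto $\Hom(\Z^2,k^\times)$. So $Z$ is stable under the maps $(x,y,t)\mapsto(\lambda x,\mu y,\lambda\mu t)$, for $\lambda,\mu\in k^\times$. The closure of every orbit other than the origin contains one of the points $(1,0,0)$, $(0,1,0)$ and $(0,0,1)$. We exclude these three points using Corollary~\ref{cor:drop}.

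Let $q=(1,0,0)$ and let $w$ be a $q$-valuation. Then $w(x)=0$, $w(y)=w(t)=1$ and $w(s)=0$. In the valuation ring of $w$ the element $s-c_i$ divides $s^3-c_i^3=(t-c_i^3xy)/(xy)$, which has value $0$. Hence $w(s-c_i)=0$, and $w(\chi_{u,v})=v$ by \eqref{eq:fifth}. By Lemma~\ref{lem:ring} the element $\chi_{8/5,\,4/5}$ belongs to $R$, and its value is $4/5$.

For $q=(0,1,0)$ the same argument gives $w(\chi_{u,v})=u$, and the element $\chi_{4/5,\,7/5}$ of $R$ has value $4/5$.

For $q=(0,0,1)$ take $f=xys^2$. Since $f^3=xyt^2$, we have $f\in R$ and $w(f)=2/3$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thmA}}

By Lemma~\ref{lem:origin} and Proposition~\ref{prop:mult}, the normalized blowup of $X_c$ at $p_c$ is the normalization of $\Bl_0\A^3$ in $L$. Consider the chart of $\Bl_0\A^3$ with coordinates
\[
x'=y/x,\qquad y'=x,\qquad t'=t/x.
\]
We have $s^3=t'/(x'y')$ and $xy^3=x'^3y'^4$. The element
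\[
z'=\frac{z^2}{x'y'(s-c_3)(s-c_4)}
\]
generates $L$ over $K(s)$, and it satisfies
\[
z'^5=x'y'^3(s-c_3)(s-c_1)^2(s-c_4)^3(s-c_2)^4.
\]
These are the equations \eqref{eq:main} for the quadruple $c'$, so the normalization of the chart in $L$ is $X_{c'}$. The origin of the chart lies on the exceptional divisor, hence $p_{c'}$ lies above $p_c$. This proves \ref{A:blow}.

For any $\lambda\in k^\times$, replacing $(t,s,z)$ by $(\lambda^3t,\lambda s,\lambda^2z)$ shows that $X_c$ and $X_{\lambda c}$ are isomorphic. The quadruple in \ref{A:self} satisfies $c'=-\sqrt{-1}\,c$, which proves \ref{A:self}.

Finally, by Lemma~\ref{lem:ring} the three functions $xy$, $xys$ and $\chi_{7/5,\,6/5}$ belong to $R$ and vanish at $p_c$. The field that they generate contains $s$. Up to factors in $k(s)$, the first and the third are $z^5y^{-2}$ and $z^7y^{-3}$. The vectors $(5,-2)$ and $(7,-3)$ form a basis of $\Z^2$, so this field also contains $y$ and $z$, and it is equal to $L$. The three functions therefore define the morphism required in \ref{A:sand}. \hfill$\qed$

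\begin{rmk}
The successive points of multiplicity $15$ are the centers of a single valuation. Let $\gamma$ be the golden ratio, and extend to $L$ the monomial valuation that gives $(x,y,t)$ the weights $(1,\gamma,\gamma^2)$. It gives $(x',y',t')$ the proportional weights $(\gamma^{-1},1,\gamma)$, so it is centered at $p_c$, at $p_{c'}$, and so on. Thus Zariski sequences do not even uniformize this valuation.
\end{rmk}

\subsection{The implication \ref{B:blow} $\implies$ \ref{B:dim} of Corollary~\ref{corB}}

By parts \ref{A:mult} and \ref{A:blow} of Theorem~\ref{thmA}, the pairs $(X_c,p_c)$ form a trap of multiplicity $15$. Suppose that $\dim V\geq3$. In view of Proposition~\ref{prop:trap}, it suffices to find a normalized blowup of $V$ that meets this trap. We transplant the singularity by a base change, as is done for sandwiched surface singularities in \cite[\S8.1]{FFR20}.

Fix $c$, and let $X_c\to\A^3$ be the morphism of Theorem~\ref{thmA}\,\ref{A:sand}. Embed $X_c$ as a closed subvariety of $\A^3\times\A^N$ over $\A^3$, and let $\overline X$ be the normalization of its closure in $\A^3\times\PP^N$. Then $X_c$ is open in $\overline X$. The morphism $\overline X\to\A^3$ is projective and birational, so it is the blowup of a nonzero ideal $I$ by \cite[Theorem~II.7.17]{Har77}.

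Pick a smooth point $v$ of $V$. Three members of a regular system of parameters at $v$ define a smooth morphism $U\to\A^3$ on a neighborhood $U$ of $v$, which sends $v$ to the origin. Extend $I\cO_U$ to a coherent ideal sheaf on $V$, and let $Y$ be the normalized blowup of $V$ along it. The blowup of $U$ along $I\cO_U$ is $U\times_{\A^3}\overline X$, which is normal because it is smooth over $\overline X$. Hence $U\times_{\A^3}X_c$ is an open subset of $Y$. It is smooth over $X_c$ and it contains the point $(v,p_c)$, so $Y$ meets the trap. \hfill$\qed$

\section{Isolated complete intersection singularities}\label{sec:ci}

In this section we prove Theorem~\ref{thmC}. The four classes of exponents of the previous section are now replaced by independent equations, of which only the initial forms matter.

\subsection{Admissible families}

Fix $n\geq3$, set $A=k[x,y,t_1,\dots,t_{n-2}]$, and let $\m$ be the maximal ideal of the origin. We choose integers $r$ and $m$ and a sequence $(a_i)_{i\in\Z/m}$ as follows:
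\[
\begin{array}{llll}
r=5, & m=4, & (a_0,\dots,a_3)=(0,3,2,4) & \text{if }\operatorname{char}k\neq5,\\[2pt]
r=4, & m=6, & (a_0,\dots,a_5)=(0,2,1,2,2,3) & \text{if }\operatorname{char}k=5.
\end{array}
\]
In both cases $r$ is invertible in $k$, $a_0=0$, $0\leq a_i\leq r-1$, and for every $i$ we have
\begin{equation}\label{eq:rec}
a_i+a_{i+1}+r-1=rd_i+a_{i+2}\qquad\text{with }d_i\in\{1,2\}.
\end{equation}
Let $S=\Z/m\times\{1,\dots,n-2\}$ and $e=r^{|S|}$, and consider the ideal
\[
J=\m^{6r}+\big(y^{4r},\,x^{2r}y^{2r}\big)\subset\m^{4r}.
\]

\begin{defi}
A family $f=(f_{i,l})_{(i,l)\in S}$ of elements of $A$ is \emph{admissible} if the product of its members is squarefree in $A[1/xy]$ and
\[
f_{i,l}\equiv x^{a_i}y^{a_{i+1}}t_l^{r-1}\pmod J\qquad\text{for all }(i,l)\in S.
\]
We then denote by $L_f$ the field obtained from the fraction field $K$ of $A$ by adjoining an $r$-th root $z_\sigma$ of $f_\sigma$ for each $\sigma\in S$, and by $X_f=\Spec R_f$ the normalization of $\A^n$ in $L_f$.
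\end{defi}

The displayed monomial has degree smaller than $3r$, so it is the initial form of $f_{i,l}$ at the origin. For $\nu\in\{0,\dots,r-1\}^S$ write
\[
\prod_{\sigma\in S}f_\sigma^{\nu_\sigma}=b_\nu^{\,r}\,g_\nu,
\]
where $b_\nu,g_\nu\in A$ and $g_\nu$ is not divisible by the $r$-th power of a prime. Set $\zeta_\nu=b_\nu^{-1}\prod_\sigma z_\sigma^{\nu_\sigma}$, so that $\zeta_\nu^r=g_\nu$. By the squarefreeness assumption we can, and do, take for $b_\nu$ a monomial in $x$ and $y$. The next lemma is the usual description of a Kummer cover, see \cite[\S3]{EV92}.

\begin{lem}\label{lem:kummer}
The extension $L_f/K$ is Galois of degree $e$, and $R_f=\bigoplus_\nu A\zeta_\nu$.
\end{lem}

\begin{proof}
The initial form of $f_\sigma$ involves one of the $t_l$, so $f_\sigma$ has a prime factor other than $x$ and $y$. This prime occurs exactly once in the product of the family. Hence the $f_\sigma$ generate a subgroup $(\Z/r)^S$ of $K^\times/K^{\times r}$, and the first assertion follows from Kummer theory. The Galois group has order prime to the characteristic, so $R_f$ is the direct sum of its intersections with the eigenspaces $K\zeta_\nu$. For $b\in K$, the element $b\zeta_\nu$ is integral over $A$ if and only if $b^rg_\nu\in A$, that is if and only if $b\in A$.
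\end{proof}

\subsection{Admissible families define a trap}

\begin{lem}\label{lem:ci-mult}
Let $f$ be admissible. Then $X_f$ has a single point $p_f$ above the origin. It has multiplicity $e$, and it is isolated among the points of multiplicity $e$.
\end{lem}

\begin{proof}
We first show that $g_\nu\in\m^r$ for all $\nu\neq0$. Set $|\nu|=\sum_\sigma\nu_\sigma$. The initial form of $g_\nu$ is a monomial of degree $(r-1)|\nu|$ in the variables $t_l$, which settles the case $|\nu|\geq2$. If $|\nu|=1$, then $g_\nu$ is one of the $f_{i,l}$, because neither $x^r$ nor $y^r$ divides the initial form of $f_{i,l}$. Its order is $a_i+a_{i+1}+r-1$, which is at least $r$ by \eqref{eq:rec}.

It follows that the ideal generated by $\m$ and by the $\zeta_\nu$ with $\nu\neq0$ is integral over $\m R_f$. In particular it is a proper ideal, and by Lemma~\ref{lem:kummer} it is maximal. By Proposition~\ref{prop:mult} the corresponding point $p_f$ has multiplicity $e$ and is the only point above the origin.

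Now let $p$ be any point of multiplicity $e$, and let $q$ be its image in $\A^n$. Being the only point above $q$, the point $p$ is fixed by the Galois group, so all the $z_\sigma$ vanish at $p$. By Proposition~\ref{prop:mult}\,\ref{m:3} we get $\ord_qf_\sigma\geq r$ for all $\sigma$. Thus $q$ lies in the closed subscheme $W$ of $\A^n$ defined by the Hasse derivatives of order at most $r-1$ of the $f_\sigma$. Since $a_0=0$, the derivatives
\[
\partial_{t_1}^{(r-1)}f_{-1,1},\qquad \partial_{t_1}^{(r-1)}f_{0,1},\qquad \partial_y^{(a_1)}f_{0,l}\quad(1\leq l\leq n-2)
\]
have initial forms $x^{a_{-1}}$, $y^{a_1}$ and $t_l^{r-1}$. The tangent cone of $W$ at the origin is therefore zero-dimensional, and the origin is an isolated point of $W$.
\end{proof}

\begin{prop}\label{prop:ci-trap}
The pairs $(X_f,p_f)$, for $f$ admissible, form a trap of multiplicity $e$.
\end{prop}

\begin{proof}
Condition \ref{T1} is part of Lemma~\ref{lem:ci-mult}. To prove \ref{T2}, consider the chart
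\[
\varphi\colon\A^n\to\A^n,\qquad\varphi(x,y,t_1,\dots,t_{n-2})=(y,\,xy,\,yt_1,\dots,yt_{n-2})
\]
of the blowup of the origin. We have $\varphi^*J\subset y^{2r}J$, since
\[
\varphi^*\m^{6r}\subset(y^{6r}),\qquad\varphi^*(y^{4r})=x^{4r}y^{4r},\qquad\varphi^*(x^{2r}y^{2r})=x^{2r}y^{4r}.
\]
Moreover \eqref{eq:rec} gives
\[
\varphi^*\big(x^{a_i}y^{a_{i+1}}t_l^{r-1}\big)=y^{rd_i}\cdot x^{a_{i+1}}y^{a_{i+2}}t_l^{r-1}.
\]
As $d_i\leq2$, the elements $f'_{i+1,l}=y^{-rd_i}\varphi^*f_{i,l}$ belong to $A$ and satisfy the congruences required of an admissible family. Their product is squarefree in $A[1/xy]$, because $\varphi^*$ is an automorphism of this ring. So $f'$ is admissible.

By Proposition~\ref{prop:mult}, the normalized blowup of $X_f$ at $p_f$ contains as an open subset the normalization of the chart in the field generated by the $r$-th roots of the $\varphi^*f_\sigma$. This field is $L_{f'}$, so the open subset is $X_{f'}$. Since $\varphi(0)=0$, the point $p_{f'}$ lies above $p_f$.
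\end{proof}

\subsection{Proof of Theorem~\ref{thmC}}

Let $H\subset J$ be the vector space spanned by the monomials of degrees $6r$ and $6r+1$. For $h\in H^S$ set
\[
f_{i,l}=x^{a_i}y^{a_{i+1}}t_l^{r-1}+h_{i,l}.
\]
We claim that for general $h$ the following holds at every point $q\neq0$ of $\A^n$: the differentials at $q$ of those $f_\sigma$ that vanish at $q$ are linearly independent.

Indeed, some coordinate $\xi$ is nonzero at $q$, and $H$ contains the product of $\xi^{6r}$ with every polynomial of degree at most one. So $H\to A/\m_q^2$ is surjective. Fix a nonempty subset $S'$ of $S$, and consider the set of those $h$ for which the $f_\sigma$ with $\sigma\in S'$ vanish at $q$ and have dependent differentials there. Its codimension in $H^S$ is $|S'|+(n-|S'|+1)$ if $|S'|\leq n$, and $|S'|$ otherwise. In both cases it is at least $n+1$. Since $q$ varies in a variety of dimension $n$, the claim follows.

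Fix such an $h$. The claim implies that the product of the $f_\sigma$ is squarefree in $A$. Hence $f$ is admissible and all the $b_\nu$ are equal to $1$. By Lemma~\ref{lem:kummer}, $X_f$ is then the complete intersection defined in $\A^n\times\A^S$ by the equations $z_\sigma^r=f_\sigma$. By the claim and the Jacobian criterion it is smooth away from $p_f$, while $p_f$ has multiplicity $e$. Propositions~\ref{prop:ci-trap} and~\ref{prop:trap} complete the proof. \hfill$\qed$

\begin{rmk}
The threefold \eqref{eq:ci} shows how normalizing interferes with Hironaka's process. Above the chart $\varphi$, its ordinary blowup at the origin is obtained by extracting fifth roots of
\[
x^3y^2t^4,\qquad x^2y^4t^4,\qquad x^4y^5t^4,\qquad y^3t^4,
\]
each perturbed by a multiple of $y^{25}$. These four functions have order at least $5$ along the line $y=t=0$. The ordinary blowup thus has a whole curve of points of multiplicity $625$, which is available as the next center. Normalizing removes the factor $y^5$ from the third function. This lowers the multiplicity at the general point of the curve but not at the origin, and the curve ceases to be an equimultiple center.
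\end{rmk}

\section{A toric example: proof of Theorem~\ref{thmD}}\label{sec:toric}

Let $\Lambda$ be the lattice generated by $\Z^4$ and $\frac1{27}(1,22,25,10)$. The ring $R$ of $X$ has as a basis the monomials $x^u$, where $u$ ranges over the elements of $\Lambda$ with nonnegative coordinates. It is the integral closure of $A=k[x_1,x_2,x_3,x_4]$ in an extension of degree $27$. Since $x^{27u}$ is a monomial of $A$, for every point $q$ of $\A^4$ and every $q$-valuation $w$ we have
\begin{equation}\label{eq:toric}
w(x^u)=\sum_{i\,:\,x_i(q)=0}u_i.
\end{equation}

Modulo $27$ the numbers $1$, $22$, $25$, $10$ are successive powers of $22$. Hence the nonzero classes of $\Lambda/\Z^4$ are represented by the vectors $\frac1{27}(b_1,b_2,b_3,b_4)$, where the $b_i$ are four cyclically consecutive terms in a cycle of multiplication by $22$ on the nonzero residues. These cycles are listed below.
\[
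\begin{array}{l|c}
\text{cycle} & \text{least sum of four consecutive terms}\\ \hline
(1,22,25,10,4,7,19,13,16) & 40\\
(2,17,23,20,8,14,11,26,5) & 44\\
(3,12,21) & 39\\
(6,24,15) & 51\\
(9) & 36\\
(18) & 72
\end{array}
\]
All these sums exceed $27$. So $u_1+u_2+u_3+u_4\geq1$ for every nonzero $u\in\Lambda$ with nonnegative coordinates, and $p$ has multiplicity $27$ by \eqref{eq:toric} and Proposition~\ref{prop:mult}.

Now let $q\neq0$. If no coordinate of $q$ vanishes, the points above $q$ lie in the torus of $X$ and are smooth. Otherwise choose $j$ with $x_j(q)\neq0$, and let $u$ be the $j$-th of the following elements of $\Lambda$:
\[
\tfrac1{27}(25,10,4,7),\quad\tfrac1{27}(11,26,5,2),\quad\tfrac1{27}(4,7,19,13),\quad\tfrac1{27}(10,4,7,19).
\]
The coordinates of $u$ are positive, and those other than the $j$-th add up to $21/27$, $18/27$, $24/27$ and $21/27$ respectively. Thus $0<w(x^u)<1$, and by Corollary~\ref{cor:drop} the points above $q$ have multiplicity smaller than $27$.

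Finally, consider the chart of $\Bl_0\A^4$ with coordinates $(x_2/x_1,\,x_3/x_1,\,x_4/x_1,\,x_1)$. In these coordinates the exponent vector of $x^u$ is $(u_2,u_3,u_4,u_1+u_2+u_3+u_4)$. This linear map preserves $\Z^4$, and it sends $\frac1{27}(1,22,25,10)$ to
\[
\tfrac1{27}(22,25,10,58)\equiv22\cdot\tfrac1{27}(1,22,25,10)\pmod{\Z^4}.
\]
As $22$ is invertible modulo $27$, it maps $\Lambda$ onto itself. The normalization of the chart in the function field of $X$ is therefore isomorphic to $X$. By Proposition~\ref{prop:mult} it is an open subset of the normalized blowup of $X$ at $p$, and its torus-fixed point lies above $p$. So the single pair $(X,p)$ is a trap, and Proposition~\ref{prop:trap} shows that no Zariski sequence desingularizes $X$. \hfill$\qed$

\end{document}
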